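# Almost cyclic fundamental groups of 5-manifolds with positive sectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fundamental group of a closed 5-manifold of positive sectional curvature has a cyclic subgroup of index at most a universal constant. This settles Rong's almost cyclicity conjecture in its first open dimension, with no pinching or symmetry assumption. We also prove the conjecture in every dimension $4k+1$ when the universal covering has odd Kervaire semicharacteristic. For every $n\ge5$, we show that a finite fundamental group of a closed $n$-manifold with $\sec\ge-1$ and $\operatorname{diam}\le d$ has a subgroup of bounded index generated by $n-4$ elements. The number $n-4$ is optimal.

## 0. Introduction

A closed $n$-manifold $M$ of positive sectional curvature has a finite fundamental group. Its order is at most two if $n$ is even (Synge), and it is a spherical space group if $n=3$ (Hamilton). Chern asked whether the abelian subgroups of $\pi_1(M)$ are always cyclic. The answer is no in dimension 7, where $\mathbb Z_2^2$ and $\mathbb Z_3^2$ occur ([Sh], [GS]). These examples leave open the following conjecture of Rong (cf. [Ro1,2]).

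(0.1) *The group $\pi_1(M)$ has a cyclic subgroup of index at most $w(n)$, a constant depending only on $n$.*

In odd dimensions $n\ge5$, the following is known.

(0.2) If $0<\delta\le\sec_M\le1$, there is a cyclic subgroup of index at most $w(n,\delta)$ ([Ro1]). Moreover, (0.1) holds if $M$ has an isometric circle action, or more generally a $\pi_1$-invariant isometric torus action ([Ro2]). Finer results under pinching or symmetry are in [FR2] and [Ke].

(0.3) Without pinching or symmetry, there is a *nilpotent* subgroup of index at most $w(n)$ ([KPT], [KW]). Fukaya and Yamaguchi conjectured that it can be chosen abelian whenever $\sec_M\ge0$ ([FY]). See [BNS] for dimension 4, and [Wie] for manifolds with certain torus actions.

Our first result is (0.1) in dimension 5.

**Theorem A.** *There is a constant $w$ such that the fundamental group of any closed 5-manifold of positive sectional curvature has a normal cyclic subgroup of index at most $w$.*

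In particular, in dimension 5 Chern's question has a positive answer for $p$-subgroups with $p>w$. The universal covering $\tilde M$ in Theorem A need not be a sphere, in view of the positively curved metric on $S^2\times S^3$ in [GFL].

Theorem A extends to all higher dimensions as follows.

**Theorem B.** *Let $M$ be a closed $n$-manifold, $n\ge5$, with finite fundamental group and*
$$\sec_M\ge-1,\qquad \operatorname{diam}(M)\le d.$$
*Then $\pi_1(M)$ has a nilpotent subgroup of index at most $w(n,d)$ which is generated by $n-4$ elements.*

The generalized Margulis lemma of [KW] gives $n$ generators. The number $n-4$ cannot be lowered for any $n$ (Example 2.1). If $\sec_M\ge0$, then by scaling the index depends only on $n$.

The *Kervaire semicharacteristic* of a closed oriented $(4k+1)$-manifold $N$ is
$$\kappa(N)=\sum_{j=0}^{2k}b_j(N;\mathbb Q)\pmod 2.$$

**Theorem C.** *Let $M$ be as in Theorem B, with $n=4k+1$. If $\kappa(\tilde M)$ is odd, then $\pi_1(M)$ has a normal cyclic subgroup of index at most $w(n,d)$.*

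Thus (0.1) holds whenever $\tilde M$ is a rational homology $(4k+1)$-sphere, whatever the torsion in its homology. Such manifolds were studied under torus symmetry in [Ke]. We do not settle (0.1) in general for $n\ge7$.

Our results also remove, in dimensions 5 and 7, the circle action assumed in the discrete symmetry rank theorem of [FR1].

**Corollary 0.4.** *There is a constant $p_0$ with the following property. Suppose that $\mathbb Z_p^r$, with $p\ge p_0$ prime, acts effectively and isometrically on a closed simply connected $n$-manifold $M$ of positive sectional curvature, where $n=5$ or $7$. Then $r\le\frac{n+1}2$, and equality implies that $M$ is homeomorphic to a sphere.*

Our approach comes from the work of Fang and Rong on pinched 5-manifolds ([FR2]). There a large fundamental group forces $M$ to collapse, and the collapse yields a torus action on $\tilde M$. The group is then controlled through the topology of the low-dimensional orbit space.

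The simplest argument of this kind runs as follows. If $T^r$, $r\ge1$, acts freely on a closed simply connected $n$-manifold, then the orbit space has $b_1=0$ and $b_2\ge r$. By Poincaré duality it cannot be 3-dimensional, so $r\ne n-3$.

Without an upper curvature bound, collapsing gives no torus action. We show that the *homology* of the orbit space can nevertheless be constructed from a large finite group acting freely, provided that the Betti numbers are bounded. This leads to three topological results. Throughout, manifolds are connected, actions are smooth, $p$ is a prime, $q>1$ is a power of $p$, and $b(N;\mathbb F)$ is the total Betti number.

**Theorem D.** *If $\mathbb Z_q^2$ acts freely on a closed simply connected 5-manifold $N$, then*
$$b_2(N;\mathbb F_p)\ge2q-3.$$

Equality holds for the covering $S^2\times S^3\to\mathbb RP^2\times\mathbb RP^3$.

**Theorem E.** *Given $n\ge5$ and $B$, there is $q_0$ such that neither of the following groups acts freely on a closed simply connected $n$-manifold $N$ with $b(N;\mathbb F_p)\le B$:*

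*(E1) $\mathbb Z_q^{n-3}$, where $q\ge q_0$;*

*(E2) a group of exponent $p$ and order $p^{n-3}$, where $p\ge q_0$.*

**Theorem F.** *Given $n=4k+1\ge5$ and $B$, there is $q_0$ with the following property. Let $p$ be odd, and let $N$ be a closed oriented $n$-manifold with $b(N;\mathbb F_p)\le B$. If $\mathbb Z_q^2$ acts freely on $N$ and $q\ge q_0$, then $\kappa(N)$ is even.*

The principle that large $p$-tori behave like tori is familiar in transformation groups ([AP], [Ha], [Mu]). The closest earlier result to Theorem E is that of Carlsson and Baumgartner ([AP], Theorem 1.4.14). It bounds the rank of a homologically trivial free $\mathbb Z_p^r$-action by the number of nonzero homology groups, which does not exclude $r=2$ in dimension 5. Theorem F is a discrete analogue of Atiyah's theorem that two independent vector fields force $\kappa=0$ ([At]).

We outline the proofs. For Theorem E, the homology of the missing orbit space is that of $N/G$ with coefficients in the polynomial functions on $G$. Homology and cohomology with these coefficients differ by a shift of degree, as in Milnor's duality for infinite cyclic coverings ([Mi]). Theorem D is a direct count in a minimal chain complex. For Theorem F we pass to a limit of such complexes over a power series ring. This limit is the patching construction of Taylor–Wiles and Calegari–Geraghty ([CG]), in the ultraproduct form of [Sc].

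The paper has two parts. In Part I (§§1–2) we deduce Theorems A–C and Corollary 0.4 from Theorems D–F. In Part II we make preparations (§3) and prove Theorems D, E and F (§§4–6).

# Part I. Proofs of Theorems A–C by assuming Theorems D–F

## 1. Proof of Theorem A by Assuming Theorem D

### a. Consequences of a lower curvature bound

Curvature enters the proofs of Theorems A–C only through the next two results.

**Theorem 1.1 ([Gr]).** *A closed $n$-manifold $N$ with $\sec_N\ge-1$ and $\operatorname{diam}(N)\le d$ satisfies $b(N;\mathbb F)\le B(n,d)$ for every field $\mathbb F$.*

We call a group *$n$-nilpotent* if it has a central series of length at most $n$ with cyclic factors. Such a group has class at most $n$, and each of its subgroups is generated by $n$ elements.

**Theorem 1.2 ([KW], cf. [KPT]).** *Let $M$ be a closed $n$-manifold with $\operatorname{Ric}\ge-(n-1)$.*

*(1.2.1) (Generalized Margulis lemma.) There are $\epsilon(n),C(n)>0$ such that, for any $x\in M$, the subgroup of $\pi_1(M,x)$ generated by loops of length at most $\epsilon(n)$ has an $n$-nilpotent subgroup of index at most $C(n)$.*

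*(1.2.2) (Diameter ratio theorem.) If $\pi_1(M)$ is finite and $\operatorname{diam}(M)\le d$, then $\operatorname{diam}(\tilde M)\le\tilde d(n,d)$.*

**Corollary 1.3.** *Let $M$ be as in Theorem B. There is $B=B(n,d)$ such that $b(\tilde M;\mathbb F)\le B$ for every field $\mathbb F$, and $\pi_1(M)$ has an $n$-nilpotent subgroup of index at most $B$.*

*Proof.* The first assertion follows from (1.2.2) and Theorem 1.1.

Let $\Gamma_\epsilon$ be the subgroup generated by the short loops in (1.2.1), and let $\tilde x$ be a lift of $x$. Elements of distinct left cosets of $\Gamma_\epsilon$ send $\tilde x$ to points more than $\epsilon(n)$ apart. Volume comparison on $\tilde M$ therefore bounds the index of $\Gamma_\epsilon$. Now apply (1.2.1). ∎

When $\sec_M\ge0$ we may scale so that $\operatorname{diam}(\tilde M)=1$, and (1.2.2) is not needed.

### b. A criterion for few generators

For a finite $p$-group $P$, let $P^m$ be the subgroup generated by all $m$-th powers, and let $d(P)$ be the minimal number of generators. Recall that $P$ is *powerful* if $[P,P]\subset P^p$ for odd $p$, or $[P,P]\subset P^4$ for $p=2$. We need the following facts.

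(1.4.1) If $P$ has class less than $p$, then the solutions of $g^p=1$ form a subgroup of order $[P:P^p]$ (P. Hall's theory of regular $p$-groups; [Hu], III.10).

(1.4.2) If every subgroup of $P$ is generated by $n$ elements, then $P$ has a powerful subgroup whose index is bounded in terms of $p$ and $n$. If $P_0$ is powerful, then so is $P_a=P_0^{p^a}$, and
$$P_a^{p^l}=P_{a+l},\qquad [P_a:P_{a+1}]=p^{d(P_a)}$$
(Lubotzky–Mann; [DDMS], Chapter 2).

(1.4.3) If $P$ is powerful, then the equation $g^{p^l}=1$ has exactly $[P:P^{p^l}]$ solutions in $P$ ([Fe]).

**Lemma 1.5.** *Let $\Gamma$ be a finite $n$-nilpotent group, and let $r,q_0\ge2$. Assume that, for all primes $p$,*

*(1.5.1) $\Gamma$ contains no $\mathbb Z_q^r$ with $q\ge q_0$;*

*(1.5.2) if $p\ge q_0$, then $\Gamma$ contains no subgroup of exponent $p$ and order $p^r$.*

*Then $\Gamma$ has a subgroup which is generated by $r-1$ elements and whose index is bounded in terms of $n$ and $q_0$.*

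Note that for $r=2$, (1.5.1) implies (1.5.2).

*Proof.* The group $\Gamma$ is the product of its Sylow subgroups. A product of $(r-1)$-generated groups of coprime orders is $(r-1)$-generated. So we may treat each Sylow $p$-subgroup $P$ separately, provided that we shrink it only for boundedly many $p$.

Case 1. Suppose $p\ge\max\{q_0,n+1\}$. By (1.4.1), $P$ has a subgroup of exponent $p$ and order $[P:P^p]\ge p^{d(P)}$. Hence $d(P)\le r-1$ by (1.5.2).

Case 2. Suppose $p<\max\{q_0,n+1\}$. Let $q=p^j$ be the least power of $p$ with $q\ge q_0$. Choose a powerful subgroup $P_0\subset P$ of bounded index, and put
$$E=\{g\in P_0:\ g^q=1\}.$$
By (1.4.2) and (1.4.3), $|E|\le q^n$. The kernel of the conjugation action of $P_0$ on $E$ has index at most $(q^n)!$. It therefore contains $P_a$ for a bounded $a$.

It follows that $A=E\cap P_a$ is a central subgroup of $P_a$. For $l\le j$ it has $[P_a:P_{a+l}]$ elements of order dividing $p^l$. Comparing $l=j$ with $l=j-1$, we see that $A$ has exactly $d(P_{a+j-1})$ cyclic factors of order $q$. By (1.5.1), $d(P_{a+j-1})\le r-1$. Finally, $[P_0:P_{a+j-1}]\le p^{n(a+j-1)}$ is bounded. ∎

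### c. Proof of Theorem A by assuming Theorem D

Scale $M$ so that $\operatorname{diam}(\tilde M)=1$. Let $B$ and the 5-nilpotent subgroup $\Gamma\subset\pi_1(M)$ be given by Corollary 1.3.

Every subgroup of $\Gamma$ acts freely on $\tilde M$. If $\mathbb Z_q^2\subset\Gamma$, then $2q-3\le B$ by Theorem D. By Lemma 1.5 with $r=2$, the group $\pi_1(M)$ has a cyclic subgroup of index at most a universal constant $w'$. The intersection of its conjugates is a normal cyclic subgroup of index at most $w'!$. ∎

## 2. Proof of Theorems B and C by Assuming Theorems E and F

### d. Proof of Theorem B by assuming Theorem E

Let $B$ and $\Gamma\subset\pi_1(M)$ be given by Corollary 1.3. Theorem E, applied to $\tilde M$, verifies (1.5.1) and (1.5.2) with $r=n-3$. Lemma 1.5 completes the proof. ∎

**Example 2.1.** Let $Y$ be the connected sum of $n-4$ copies of $\mathbb CP^2$. Let $N\to Y$ be the principal $T^{n-4}$-bundle whose Euler classes form a basis of $H^2(Y;\mathbb Z)$. Then $N$ is a simply connected $n$-manifold. Fix an invariant metric on $N$, scaled so that $|\sec_N|\le1$.

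The quotients $N/\mathbb Z_p^{n-4}$ satisfy the assumptions of Theorem B with $d=\operatorname{diam}(N)$. The only subgroup of $\mathbb Z_p^{n-4}$ of index less than $p$ is the whole group. Hence $n-4$ is optimal.

*Proof of Corollary 0.4.* Take $p_0$ large, and assume $r\ge\frac{n+1}2$. Then $r\ge n-3$, so $G=\mathbb Z_p^r$ does not act freely, by Theorems 1.1 and E.

Let $H$ be an isotropy group of maximal rank $s\ge1$, and let $F$ be a component of $M^H$. The isotropy representation shows that $\dim F$ is odd and at most $n-2s$. By Smith theory, $M^H$ has at most $b(M;\mathbb F_p)<p$ components. Thus $G$ preserves $F$, and $G/H$ acts freely on $F$ by the maximality of $s$.

The quotient $F/G$ is a circle or a positively curved manifold of dimension 3 or 5. Its fundamental group has a cyclic subgroup of bounded index. (In dimension 3, apply Theorem B to the product with $S^2$.) This group maps onto $G/H$, so $G/H$ is cyclic for large $p$. Hence $r\le s+1\le\frac{n+1}2$.

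In the case of equality, $H$ acts on the normal space of $F$ by $s$ independent characters. Some subgroup of order $p$ then has a fixed point component of codimension two. By Wilking's connectedness and periodicity theorems ([Wi]), an odd-dimensional closed simply connected positively curved manifold with a closed totally geodesic submanifold of codimension two is homeomorphic to a sphere. ∎

### e. Proof of Theorem C by assuming Theorem F

For the prime 2 we use a theorem of Davis and Weinberger.

**Theorem 2.2 ([Da], cf. [Ke]).** *Let a finite group act freely on a closed oriented $(4k+1)$-manifold $N$, and trivially on $H^*(N;\mathbb Q)$. If $\kappa(N)$ is odd, then the group is the product of a cyclic 2-group and a group of odd order.*

*Proof of Theorem C.* Let $B$ and $\Gamma$ be given by Corollary 1.3, and suppose that $\mathbb Z_q^2\subset\Gamma$. If $p$ is odd, then Theorem F bounds $q$.

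Let $p=2$. By Minkowski's theorem, the kernel of the action of $\mathbb Z_q^2$ on $H^*(\tilde M;\mathbb Q)$ has index at most a constant $\mu(B)$. This kernel is cyclic by Theorem 2.2, so its index is at least $q$. Hence $q\le\mu(B)$.

We conclude by Lemma 1.5 with $r=2$, as in the proof of Theorem A. ∎

**Remark 2.3.** For $k\ge2$ the parity assumption in Theorem C cannot be dropped, as the manifolds $S^3/\mathbb Z_p\times S^3/\mathbb Z_p\times S^{4k-5}$ show.

# Part II. Proofs of Theorems D–F

## 3. Preparations

### a. Ultraproducts

Fix a non-principal ultrafilter on $\mathbb N$. Given primes $p_i$ and $\mathbb F_{p_i}$-vector spaces $E_i$, defined for all large $i$, we write $[E_i]$ for their ultraproduct. It is a vector space over the field $K=[\mathbb F_{p_i}]$.

The functor $(E_i)\mapsto[E_i]$ is exact, and so are direct limits. Both may therefore be applied termwise to long exact sequences and to first quadrant spectral sequences.

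### b. A minimal complex with duality

If a $p$-group $G$ acts freely on a closed oriented $n$-manifold $N$, then it preserves the mod $p$ fundamental class. Hence $X=N/G$ is $\mathbb F_p$-orientable.

Assume now that $G$ is abelian. Then $R=\mathbb F_p[G]$ is a commutative local ring. Its maximal ideal $\mathfrak m$ is the augmentation ideal, and it has the involution $\bar g=g^{-1}$. Our sesquilinear pairings are linear in the first variable.

**Lemma 3.1.** *There is a complex $C_n\to\dots\to C_0$ of finitely generated free $R$-modules, with differential $\partial$, such that:*

*(3.1.1) $\partial C\subset\mathfrak mC$, $\operatorname{rank}C_j=b_j(X;\mathbb F_p)$, and $H_j(C)\cong H_j(N;\mathbb F_p)$.*

*(3.1.2) There are perfect sesquilinear pairings $C_j\times C_{n-j}\to R$ with $\langle\partial\alpha,\beta\rangle=\pm\langle\alpha,\partial\beta\rangle$, the sign depending only on the degree.*

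*(3.1.3) If $p$ is odd and $n=4k+1$, the pairings can be chosen so that $\langle\partial\alpha,\beta\rangle=-\overline{\langle\partial\beta,\alpha\rangle}$ for $\alpha,\beta\in C_{2k+1}$.*

*(3.1.4) If $b(N;\mathbb F_p)\le B$ and $z\in\mathfrak m$, then multiplication by $z^B$ on $C$ is null-homotopic.*

*Proof.* Lift an ordered triangulation of $X$ to $N$. The simplicial cochains $C^*(N;\mathbb F_p)$ form a bounded complex of finitely generated free $R$-modules. For cochains of complementary degrees put
$$\langle\alpha,\beta\rangle=\sum_{g\in G}(\alpha\smile g\beta)[N]\cdot g.$$
This pairing is sesquilinear, and
$$\langle\delta\alpha,\beta\rangle=-(-1)^{|\alpha|}\langle\alpha,\delta\beta\rangle\qquad\text{when }|\alpha|+|\beta|=n-1.\tag{3.2}$$
Summation over fibers identifies $C^*(N;\mathbb F_p)\otimes_R\mathbb F_p$ with $C^*(X;\mathbb F_p)$. Under this identification the pairing reduces to the cup product pairing of $X$.

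Since $R$ is local, $C^*(N;\mathbb F_p)$ is the direct sum of a contractible complex and a free complex $C^*$ with $\delta C^*\subset\mathfrak mC^*$. Then $C^*/\mathfrak mC^*=H^*(X;\mathbb F_p)$. The restriction of the pairing to $C^*$ is perfect modulo $\mathfrak m$, by Poincaré duality on $X$. Hence it is perfect. Setting $C_j=C^{n-j}$ and using Poincaré duality on $N$, we obtain (3.1.1) and (3.1.2).

If $p$ and $n$ are odd, replace the pairing by $\frac12\big(\langle\alpha,\beta\rangle+\overline{\langle\beta,\alpha\rangle}\big)$. Identity (3.2) still holds, because the two degrees in it have the same parity. The reduction modulo $\mathfrak m$ is unchanged, because classes of complementary degrees in $H^*(X;\mathbb F_p)$ commute. Now (3.2) with $|\alpha|=|\beta|=2k$ gives (3.1.3).

Finally, in the derived category of $R$, the complex $C$ is an iterated extension of at most $B$ shifts of $R/\mathfrak m$. The element $z$ acts as zero on each of these, so $z^B$ acts as zero on $C$ in the derived category. As $C$ is bounded and free, this proves (3.1.4). ∎

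## 4. Proof of Theorem D

Let $g,h$ generate $G=\mathbb Z_q^2$, and put $x=g-1$, $y=h-1$. Then
$$R=\mathbb F_p[x,y]/(x^q,y^q).$$
Let $C$ be as in Lemma 3.1, and put $b=\operatorname{rank}C_2$. We first determine $\partial_1$, $\partial_2$ and $\partial_4$. We then compare the cycles and the boundaries in $C_2$ modulo $\mathfrak m^q$.

### a. The differentials

Since $N$ is simply connected, the sequence $C_2\to C_1\to C_0\to\mathbb F_p\to0$ is exact. Because $\partial C\subset\mathfrak mC$, we may choose bases such that
$$C_0=R,\qquad C_1=R^2,\qquad \partial(u,v)=xu+yv.$$

The minimal resolution of $\mathbb F_p$ over $R$ is the tensor product of two periodic resolutions. It shows that $\ker\partial_1$ is minimally generated by $(-y,x)$, $(x^{q-1},0)$ and $(0,y^{q-1})$. Hence $b\ge3$, and $C_2$ has a basis $e_1,\dots,e_b$ with
$$\partial e_1=(-y,x),\quad\partial e_2=(x^{q-1},0),\quad\partial e_3=(0,y^{q-1}),\quad\partial e_j=0\ \ (j\ge4).\tag{4.1}$$

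Let $f_1,\dots,f_b$ be the dual basis of $C_3$. By (3.1.2), $\partial_4$ is up to sign the conjugate transpose of $\partial_2$. So its image contains
$$-\bar yf_1+\bar x^{q-1}f_2\qquad\text{and}\qquad\bar xf_1+\bar y^{q-1}f_3.$$
Apply $\partial$ to these two elements. Since $\partial f_2,\partial f_3\in\mathfrak mC_2$, and since $\bar x,\bar y$ generate $\mathfrak m$, we get
$$\mathfrak m\cdot\partial f_1\subset\mathfrak m^qC_2.\tag{4.2}$$

### b. Counting cycles and boundaries

Let $\pi:C_2\to(R/\mathfrak m^q)^{b-1}$ be the map which drops the $e_1$-coordinate and reduces modulo $\mathfrak m^q$. Dimensions below are over $\mathbb F_p$.

By (4.1), the elements
$$xe_2,\qquad ye_2+x^{q-1}e_1,\qquad ye_3,\qquad xe_3-y^{q-1}e_1,\qquad e_4,\dots,e_b$$
are cycles. Therefore
$$\dim\pi(\ker\partial_2)\ge(b-1)\dim(R/\mathfrak m^q)-2.$$

By (4.2), $\pi(\partial f_1)$ is annihilated by $\mathfrak m$. For $j\ge2$, the element $\pi(\partial f_j)$ is annihilated by $\mathfrak m^{q-1}$. Therefore
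$$\dim\pi(\operatorname{im}\partial_3)\le1+(b-1)\dim(R/\mathfrak m^{q-1}).$$

The $q$ monomials of degree $q-1$ form a basis of $\mathfrak m^{q-1}/\mathfrak m^q$. Since $H_2(C)$ maps onto $\pi(\ker\partial_2)/\pi(\operatorname{im}\partial_3)$, we conclude that
$$b_2(N;\mathbb F_p)\ge(b-1)q-3\ge2q-3.\qquad∎$$

## 5. Proof of Theorem E

Put $r=n-3$, and put $q=p$ in case (E2). We argue by contradiction. Assume that groups $G_i$ of type (E1) or (E2), with $q_i\to\infty$, act freely on closed simply connected $n$-manifolds $N_i$ with $b(N_i;\mathbb F_{p_i})\le B$. After passing to a subsequence, the numbers $b_j(N_i;\mathbb F_{p_i})$ do not depend on $i$. We usually omit the index $i$.

### a. Polynomial functions on $G$

We identify $G$, as a set, with $\mathbb Z_q^r$. In case (E1) we use the standard coordinates $t_1,\dots,t_r$.

In case (E2) we may assume $p>r$. By the Lazard correspondence ([Kh], Chapter 10), $G$ is a nilpotent $r$-dimensional Lie algebra $L$ over $\mathbb F_p$, with the Baker–Campbell–Hausdorff product. Choose linear coordinates such that the subspaces $L_s=\{t_1=\dots=t_s=0\}$ satisfy $[L,L_{s-1}]\subset L_s$.

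In both cases the following hold.

(5.1.1) For $0\le s\le r$, the coordinates $t_1,\dots,t_s$ define a quotient group $Q_s$ of $G$. For $s\ge1$, the kernel $Z_s$ of $Q_s\to Q_{s-1}$ is central and cyclic of order $q$. It acts on $Q_s$ by translating $t_s$.

(5.1.2) A left translation adds to $t_a$ a constant in case (E1), and a polynomial of degree at most $r$ in $t_1,\dots,t_{a-1}$ in case (E2).

For $0\le j<q-1$, let $V^s_j$ be the $\mathbb F_p$-span of the following functions on $Q_s$:
$$\binom{t_1}{m_1}\cdots\binom{t_s}{m_s},\qquad m_a\ge0,\quad\sum_ar^am_a\le j.$$
These functions are well defined, because $\binom tm$ modulo $p$ has period $q$ when $m<q$. They are linearly independent, because the matrix $\big(\binom tm\big)_{0\le t,m<q}$ is unitriangular.

The space $V^s_j$ is invariant under left translations. In case (E1) this follows from Vandermonde's identity. In case (E2), $V^s_j$ is the space of polynomials of weight at most $j$, where $t_a$ has weight $r^a$, and invariance follows from (5.1.2).

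Thus $V^s_0\subset V^s_1\subset\cdots$ are $Q_s$-modules, each defined for all large $i$. Put
$$h^a(s)=\varinjlim_j\,[H^a(Q_s;V^s_j)],\qquad h_a(s)=\varinjlim_j\,[H_a(Q_s;V^s_j)].$$

The next lemma says that these groups look like the cohomology and the homology of $BT^s$, the latter shifted by $s$.

**Lemma 5.2.** *For $0\le s\le r$:*

*(5.2.1) $h^a(s)=0$ for odd $a$, $\dim_Kh^0(s)=1$, and $\dim_Kh^2(s)=s$.*

*(5.2.2) $h_a(s)=0$ unless $a-s$ is even and nonnegative.*

*Proof.* For $s=0$ both theories equal $K$ in degree $0$ and vanish elsewhere. Let $s\ge1$. Let $c$ be the generator of $Z_s$ which acts on functions by $t_s\mapsto t_s+1$, and put $\Delta=c-1$. Then $\Delta\binom{t_s}m=\binom{t_s}{m-1}$ for $m\ge1$. This has three consequences:

- The kernel of $\Delta$ on $V^s_j$ is $V^{s-1}_j$.
- We have $V^s_j\subset\Delta(V^s_{j+r^s})$.
- The norm $1+c+\dots+c^{q-1}=\Delta^{q-1}$ vanishes on $V^s_j$.

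The periodic resolution of $Z_s$ now gives, for $l\ge0$,
$$H^{2l}(Z_s;V^s_j)=H_{2l+1}(Z_s;V^s_j)=V^{s-1}_j,$$
$$H^{2l+1}(Z_s;V^s_j)=H_{2l}(Z_s;V^s_j)=V^s_j/\Delta V^s_j.$$
These identifications are natural in $j$. They are $Q_{s-1}$-equivariant because $Z_s$ is central. For the modules in the second line, the map from level $j$ to level $j+r^s$ is zero.

Take the Hochschild–Serre spectral sequences of $Z_s\to Q_s\to Q_{s-1}$ ([Br], VII.6). Apply the ultraproduct, and then the direct limit over $j$. We obtain spectral sequences converging to $h^*(s)$ and $h_*(s)$, with
$$E_2^{a,b}=\begin{cases}h^a(s-1),&b\text{ even},\\0,&b\text{ odd},\end{cases}\qquad\quad E^2_{a,b}=\begin{cases}0,&b\text{ even},\\h_a(s-1),&b\text{ odd}.\end{cases}$$

By induction, the first is concentrated in even total degrees. So it degenerates, and (5.2.1) follows. The second is concentrated in total degrees $s,s+2,s+4,\dots$, which gives (5.2.2). ∎

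### b. The homology of the orbit space

Let $X=N/G$. Regard $V_j=V^r_j$ as a local system on $X$, and define
$$\mathcal H^a=\varinjlim_j\,[H^a(X;V_j)],\qquad\mathcal H_a=\varinjlim_j\,[H_a(X;V_j)].$$
Here $\mathcal H^a$ plays the role of $H^a(N/T^r)$, and $\mathcal H_{r+a}$ that of $H_a(N/T^r)$. The next lemma corresponds to the statements $b_2\ge r$ and $b_1=0$ in the introduction.

**Lemma 5.3.** *We have $\dim_K\mathcal H^2\ge r$ and $\mathcal H_{r+1}=0$.*

*Proof.* Since $N$ is the universal covering of $X$, the natural map $H^2(G;V_j)\to H^2(X;V_j)$ is injective. Hence $h^2(r)$ embeds in $\mathcal H^2$, and (5.2.1) gives the first assertion.

The Cartan–Leray spectral sequences of $N\to X$ ([Br], VII.7) give a spectral sequence
$$E^2_{a,b}=\varinjlim_j\,\big[H_a\big(G;H_b(N;\mathbb F_p)\otimes V_j\big)\big]\ \Longrightarrow\ \mathcal H_{a+b}.$$
As $G$ is a $p$-group, $H_b(N;\mathbb F_p)$ has a filtration whose quotients are the trivial module $\mathbb F_p$. The length of this filtration does not depend on $i$; this is where the Betti number bound is used. By the long exact sequences of the filtration, $E^2_{a,b}=0$ whenever $h_a(r)=0$.

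Let $a+b=r+1$. If $a<r$ or $a=r+1$, then $E^2_{a,b}=0$ by (5.2.2). If $a=r$, then $b=1$, and $E^2_{r,1}=0$ because $H_1(N;\mathbb F_p)=0$. Hence $\mathcal H_{r+1}=0$. ∎

*Proof of Theorem E.* Cap product with the mod $p$ fundamental class of $X$ gives isomorphisms
$$H^2(X;V_j)\cong H_{n-2}(X;V_j),$$
natural in $j$. Since $n-2=r+1$, we get $\mathcal H^2\cong\mathcal H_{r+1}$. This contradicts Lemma 5.3. ∎

## 6. Proof of Theorem F

We again argue by contradiction. Assume that $\mathbb Z_{q_i}^2$ acts freely on $N_i$, where $p_i$ is odd, $q_i\to\infty$, $b(N_i;\mathbb F_{p_i})\le B$, and $\kappa(N_i)$ is odd. Let $X_i$ be the quotient. It is orientable because the group has odd order.

The nontrivial irreducible real representations of a group of odd order have even dimension. Hence $b_j(N_i;\mathbb Q)\equiv b_j(X_i;\mathbb Q)$ modulo 2. By [LMP], the semicharacteristic of a closed oriented $(4k+1)$-manifold is the same over all fields of characteristic different from 2. Therefore
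$$\sum_{j=0}^{2k}b_j(X_i;\mathbb F_{p_i})\quad\text{is odd}.\tag{6.1}$$

### a. The limit complex

Let $C^{(i)}$ be the complex of Lemma 3.1 over $R_i=\mathbb F_{p_i}[x,y]/(x^{q_i},y^{q_i})$, with pairings as in (3.1.3).

Since $\dim H_a(\mathbb Z_q^2;\mathbb F_p)=a+1$, the Cartan–Leray spectral sequence bounds the Betti numbers of $X_i$ in terms of $n$ and $B$. After passing to a subsequence, $\operatorname{rank}C^{(i)}_j=c_j$ does not depend on $i$. Fix bases.

Let $S=K[[x,y]]$, with the involution $\bar x=(1+x)^{-1}-1$, $\bar y=(1+y)^{-1}-1$. Note that $\operatorname{char}K\ne2$. Taking the class in $K$ of the coefficient of each monomial defines a map
$$\prod_iR_i\longrightarrow S.$$
Because $q_i\to\infty$, this is a ring homomorphism compatible with the involutions.

Apply it to the matrices of the differentials, of the pairings and their inverses, and of the homotopies in (3.1.4) for $z=x$ and $z=y$. We obtain a complex $C$ of free $S$-modules of ranks $c_j$. It satisfies (3.1.2) and (3.1.3), and
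$$x^BH_*(C)=y^BH_*(C)=0.\tag{6.2}$$
In particular, $H_*(C)$ has finite length.

### b. A linking form on the middle cycles

Let $Z\subset C_{2k}$ be the module of cycles, and let $Z'\subset Z$ be the module of boundaries. The ring $S$ is regular local of dimension two. Since $Z$ is the kernel of a map between finitely generated free $S$-modules, it is free.

**Lemma 6.3.** *The rank of $Z$ is even.*

*Proof.* Define a form on $Z'$ by
$$\lambda(\partial\alpha,\partial\beta)=\langle\partial\alpha,\beta\rangle,\qquad\alpha,\beta\in C_{2k+1}.$$
By (3.1.3), it is well defined and skew-Hermitian.

The module $Z/Z'$ has finite length and $S$ has depth two. Hence
$$\operatorname{Hom}_S(Z/Z',S)=\operatorname{Ext}^1_S(Z/Z',S)=0.$$
So every homomorphism from $Z'$ to a finitely generated free module extends uniquely to $Z$. Applying this in each variable, we extend $\lambda$ to a sesquilinear form $Z\times Z\to S$. Since $x^BZ\subset Z'$ and $S$ is a domain, the extension is skew-Hermitian and satisfies
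$$\lambda(z,\partial\beta)=\langle z,\beta\rangle\qquad\text{for all }z\in Z.$$

We claim that $\lambda$ is perfect. Let $\ell:Z\to S$ be conjugate-linear. By (3.1.2), there is $z\in C_{2k}$ with $\ell(\partial\beta)=\langle z,\beta\rangle$ for all $\beta\in C_{2k+1}$. For $\gamma\in C_{2k+2}$ we have
$$\langle\partial z,\gamma\rangle=\pm\langle z,\partial\gamma\rangle=\pm\ell(\partial\partial\gamma)=0.$$
Thus $z\in Z$. The functionals $\ell$ and $\lambda(z,\cdot)$ agree on $Z'$, and hence on $Z$. So the adjoint of $\lambda$ is a surjection between free modules of the same finite rank, and the claim follows.

The involution is trivial on $S/(x,y)=K$. Therefore $\lambda$ reduces to a nondegenerate skew-symmetric form on $Z\otimes_SK$. Since $\operatorname{char}K\ne2$, this space has even dimension. ∎

*Proof of Theorem F.* By (6.2), the complex $C$ becomes exact over the fraction field of $S$. Hence
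$$\operatorname{rank}Z=c_{2k}-c_{2k-1}+\dots+c_0.$$
This number is odd by (6.1), which contradicts Lemma 6.3. ∎
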